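\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\polylog}{polylog}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{The Low-Degree Conjecture Fails at Nearly Full Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lower bounds against low-degree polynomials are a standard form of evidence that an inference problem is computationally hard. Koehler and Mossel showed that this evidence can be badly misleading for broadcasting on trees: with $N$ leaves, polynomials of degree $N^c$ can be useless while a noise-tolerant polynomial time algorithm succeeds. Their example lies outside the setting of Hopkins's low-degree conjecture, which requires a product null distribution, permutation invariance, and noise. Within that setting, polynomial time algorithms on binary inputs were only known to beat polylogarithmic degree.

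We show that within this setting the gap is nearly as large as it could be. For every $\gamma>0$ we construct a permutation-invariant random graph on $n$ vertices in which any $n^{2-\gamma}$ edges are exactly independent and uniform, and which is distinguished from $G(n,1/2)$ in time $O(n^8)$ after a constant fraction of its edges is resampled. The exponent $2$ is optimal. We also give (1) an example with degree $n^{1-\gamma}$ that can be sampled efficiently up to vanishing error, and (2) for every noise rate less than one, a hypergraph example with degree $n^{\Omega(1)}$. In each case the algorithm is Gaussian elimination, which the noise was meant to rule out: moderate deviations of degrees and codegrees turn the noise into erasures.
\end{abstract}

\section{Introduction}
Many problems in high-dimensional statistics can be solved by exhaustive search but have no known efficient algorithm. A common way to argue that such a problem is hard is to prove that no low-degree polynomial of the data solves it \cite{HS17,Hop18,KWB19,SW22}. This method reproduces the conjectured thresholds for planted clique, community detection, tensor PCA and many other problems; see the survey \cite{Wein25}. Failure of degree $D$ is usually read as a prediction that time roughly $e^{D}$ is needed.

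Koehler and Mossel \cite{KM22} found that this prediction can be wrong by an exponential margin, even in the presence of noise. They exhibited Markov processes on trees with $N$ leaves whose root can be reconstructed efficiently from noisy leaves, although it is uncorrelated with every polynomial of degree $N^c$. Huang and Mossel \cite{HM24,HM25} then proved that degree $N^c$ has vanishing correlation with the root everywhere below the Kesten--Stigum threshold. However, as pointed out in \cite{KM22}, the corresponding testing problem has a correlated null distribution. One could therefore hope that such a large gap is impossible for the problems the method was designed for. Hopkins \cite{Hop18} made this class precise: the null distribution is a product measure, the planted distribution is invariant under relabeling the vertices of a graph or hypergraph, and a constant amount of noise is added.

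Two recent works refute Hopkins's conjecture, but both leave this hope open. Buhai, Hsieh, Jain and Kothari \cite{BHJK25} beat degree $n^{1-O(\epsilon)}$ at noise rate $\epsilon$, with an algorithm that takes quasipolynomial time. Mao \cite{Mao26} gave a polynomial time algorithm, which beats polylogarithmic degree. Both need the noise rate to be a small constant. So it remained possible that a lower bound at degree $n^{0.01}$, or at least one at degree $n^{1.99}$, rules out polynomial time. It also remained possible that the conjecture becomes true once, say, $99\%$ of the input is resampled.

We show that neither repair works. For graphs, a noise-tolerant polynomial time test can succeed when all polynomials of degree $N^{1-\gamma}$ fail completely, where $N=\binom n2$ is the size of the input and $\gamma>0$ is arbitrary (Theorem~\ref{thm:main-intro}). For hypergraphs, degree $N^{\Omega(1)}$ can be beaten at any prescribed noise rate (Theorem~\ref{thm:hyper-intro}). Thus the phenomenon discovered on trees does not depend on a correlated null distribution, and its exponent can be taken arbitrarily close to one.

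\subsection{Preliminaries}
\paragraph{Notation.} Asymptotic notation refers to $n\to\infty$ with all other parameters fixed, and $n$ is always sufficiently large. Logarithms are natural, $\|\cdot\|$ is the Euclidean or operator norm, and $\sgn(0)=1$. The letter $C$ denotes an absolute constant which may change from line to line. For a vector $z$ we write $z^J=\prod_{w\in J}z_w$.

\paragraph{Planted distributions and noise.} An $r$-uniform hypergraph on $[n]$ is an array $A\in\{\pm1\}^{\binom{[n]}r}$ with $N=\binom nr$ entries. The null distribution $Q$ is the uniform measure on such arrays. For $r=2$ it is $G(n,1/2)$. A distribution is \emph{invariant} if it is preserved by all permutations of $[n]$.

\begin{defn}
The \emph{$\epsilon$-noisy version} $A'$ of $A$ is obtained by replacing each entry, independently with probability $\epsilon$, by a fresh uniform sign. If $A\sim P$, the law of $A'$ is denoted $P_\epsilon$. A test \emph{distinguishes} $P_\epsilon$ from $Q$ if it accepts with probability $1-o(1)$ under $P_\epsilon$ and with probability $o(1)$ under $Q$.
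\end{defn}

\paragraph{The low-degree conjecture.} The degree-$D$ advantage of $P$ is the supremum of $(\E_Pf-\E_Qf)/\sqrt{\mathrm{Var}_Qf}$ over nonconstant multilinear polynomials $f$ of degree at most $D$. Hopkins's conjecture \cite[Conjecture 2.2.4]{Hop18} says that if $P$ is invariant and has bounded advantage at some degree $D\ge(\log n)^{1+\Omega(1)}$, then for every fixed $\epsilon>0$ no polynomial time test distinguishes $P_\epsilon$ from $Q$. Its quantitative form predicts that time $n^{D/\polylog n}$ is necessary; see \cite{BHJK25}. Our examples satisfy the strongest possible form of the hypothesis.

\begin{defn}
A random vector of signs $z$ is \emph{$D$-wise uniform} if $\E z^J=0$ whenever $1\le|J|\le D$. Equivalently, every set of at most $D$ coordinates is uniformly distributed.
\end{defn}

This holds exactly when the degree-$D$ advantage is zero. It is preserved by noise and by taking mixtures.

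\paragraph{Parity systems.} A \emph{parity system} is a list $b(x)=(b_1(x),\ldots,b_K(x))$ of monomials in $\pm1$ variables $x$. A \emph{dependency} is a nonempty $F\subseteq[K]$ such that every variable occurs in an even number of the monomials indexed by $F$. If there is no dependency of size at most $D$ and $x$ is uniform, then $b(x)$ is $D$-wise uniform. Gaussian elimination over $\mathbb F_2$ decides whether a set of equations of the form $b_i(x)=\pm1$ is solvable.

\subsection{Our Results}
\paragraph{Results for graphs.} Our main result is the following.

\begin{theorem}[Theorem~\ref{thm:main} below]\label{thm:main-intro}
There is an absolute constant $c_0>0$ such that the following holds for every $\gamma\in(0,1)$. There are an invariant distribution $P$ on $n$-vertex graphs and a deterministic test running in time $O(n^8)$ such that:
\begin{enumerate}
\item $P$ is $n^{2-\gamma}$-wise uniform;
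\item the test distinguishes $P_\epsilon$ from $G(n,1/2)$ for every $0\le\epsilon\le c_0\gamma^2$.
\end{enumerate}
\end{theorem}

The test is a single algorithm for all $n$ and uses no advice. For this problem the quantitative conjecture predicts running time $\exp(n^{2-\gamma-o(1)})$.

The theorem can also be read in the estimation language of \cite{KM22,SW22}. Let $Y$ be a uniform sign, and draw a graph $X$ from $P_\epsilon$ if $Y=1$ and from $Q$ otherwise. Then $\E[f(X)Y]=0$ for every polynomial $f$ of degree at most $n^{2-\gamma}$, while $Y$ can be recovered in polynomial time with probability $1-o(1)$.

\begin{remark}[Tightness]
A $\binom n2$-wise uniform graph is exactly $G(n,1/2)$, so the exponent $2$ cannot be improved. Graphs are also the smallest case in which a counterexample can exist. For $r=1$, vanishing advantage at logarithmic degree implies that no test at all succeeds after noise \cite{HKK26}.
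\end{remark}

We do not know how to sample the distribution of Theorem~\ref{thm:main-intro} efficiently. At the degree reached in \cite{BHJK25}, there is a simple sampler.

\begin{theorem}[Theorem~\ref{thm:sampler} below]\label{thm:sampler-intro}
Theorem~\ref{thm:main-intro} holds with $n^{1-\gamma}$ in place of $n^{2-\gamma}$ for a distribution $P$ which can be sampled in polynomial time, without advice, to within total variation distance $o(1)$.
\end{theorem}

\paragraph{Results for hypergraphs.} If the uniformity $r$ may be a large constant, then no fixed amount of noise rescues the conjecture.

\begin{theorem}[Theorem~\ref{thm:hyper} below]\label{thm:hyper-intro}
For every $\rho\in(0,1)$ there are constants $r=O(\rho^{-4})$ and $c=\Omega(\rho^2)$, an invariant $n^c$-wise uniform distribution $P$ on $r$-uniform hypergraphs, and a deterministic polynomial time test which distinguishes $P_\epsilon$ from $Q$ for every $0\le\epsilon\le1-\rho$. Moreover, $P$ can be sampled in polynomial time to within total variation distance $o(1)$.
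\end{theorem}

\begin{remark}[Gaussian observations]
As observed in \cite{BHJK25}, Boolean examples give Gaussian ones: multiply each entry by the absolute value of an independent standard Gaussian. All marginals on $D$ entries are then standard Gaussian. Ornstein--Uhlenbeck noise flips the signs independently with a probability less than $1/2$, which tends to zero with the noise level. So all three theorems have counterparts for the Gaussian form of the conjecture proposed in \cite{HW21}, with different constants.
\end{remark}

\subsection{Further Discussion}
\paragraph{Related work: counterexamples.} The following table lists the binary examples that satisfy all of Hopkins's hypotheses.
\begin{center}
\begin{tabular}{lllll}
\hline
 & input & degree that fails & time of test & noise rate $\epsilon$\\
\hline
\cite{BHJK25} & graphs & $n^{1-O(\epsilon)}$ & $n^{O(\log n)}$ & small constant\\
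\cite{BHJK25} & $r$-uniform & $n^{1-O(\epsilon)}$ & $n^{O(\log^{1/(r-1)}n)}$ & small constant\\
\cite{Mao26} & graphs & $\polylog n$ & $O(n^2)$ & small constant\\
Theorem~\ref{thm:main-intro} & graphs & $n^{2-O(\sqrt\epsilon)}$ & $O(n^8)$ & small constant\\
Theorem~\ref{thm:hyper-intro} & $r(\epsilon)$-uniform & $n^{\Omega((1-\epsilon)^2)}$ & polynomial & any constant\\
\hline
\end{tabular}
\end{center}
The construction of \cite{BHJK25} uses list decoding of Reed--Solomon codes. It gives polynomial time for very unbalanced rectangular tensors, and its authors ask for polynomial time in the $S_n$-invariant setting. Mao's construction uses Reed--Muller codes, extends to hypergraphs, and has an exact sampler that needs advice. Chen and Li \cite{CL26} use it to obtain polynomial time eigenvector tests that beat polylogarithmic degree. Other separations drop one of the hypotheses: the symmetry \cite{HW21,BLRS26}, the product null \cite{KM22,BHJK25,JV26}, or the noise \cite{ZSWB22,DK22}. Holmgren and Wein \cite{HW21} also refuted the real-valued conjecture with resampling noise, by storing many bits in one coordinate.

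\paragraph{Noise robustness and Gaussian elimination.} The conjecture includes noise because noiseless parity systems are hard for polynomials and easy for Gaussian elimination. Our examples show that noise on the input need not put any errors into the equations. We do not solve noisy parity systems, and our results do not give algorithms for planted clique or similar problems. In contrast with the tree models of \cite{KM22}, our distributions are designed for the purpose and our algorithms are algebraic. What we show is that product structure, symmetry and noise do not suffice to turn a degree lower bound, even a nearly maximal one, into a running time lower bound.

\paragraph{Earlier ideas that we use.} The use of codes with large dual distance against the conjecture is due to \cite{HW21}. Guessing distinguished vertices to break the symmetry appears in \cite{BHJK25}, where logarithmically many are guessed; we guess two. Recognizing vertices of a random graph by their extreme degrees goes back to \cite{BES80}, and decoding by erasing unreliable symbols goes back to \cite{For66}. Counting short dependencies in a random parity system is standard; see e.g.\ \cite{FKO06}. We pass from approximate to exact independence by removing small Fourier coefficients, in the spirit of \cite{AGM03}.

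\paragraph{Open Problem.} For a fixed tree model below the Kesten--Stigum threshold, enough noise makes reconstruction impossible \cite{JM04}. This led Koehler and Mossel to suggest that, in their setting, polynomials describe the behavior at large noise. Theorem~\ref{thm:hyper-intro} does not exclude a similar picture for graphs, because its uniformity grows with the noise rate.

\begin{question}[A critical noise rate for graphs?]
Given $c>0$, is there an $\epsilon<1$ such that for every invariant $n^c$-wise uniform distribution $P$ on graphs, no polynomial time test distinguishes $P_\epsilon$ from $G(n,1/2)$?
\end{question}

It is also open whether Theorem~\ref{thm:main-intro} holds with degree $\Omega(n^2)$.

\section{Technical Overview}
\paragraph{Turning noise into erasures.} Consider polynomially many sums of about $n$ signs each, such as the degrees and codegrees of a graph. Noise of rate $\epsilon$ moves \emph{all} of them by at most $O(\sqrt{\epsilon\log n})$ standard deviations. A fraction $n^{-O(\epsilon)}$ of the sums are farther than this from zero, and for these the original sign can be read off without any error. So if we store a parity system in the signs of such sums, the algorithm sees a noiseless subsystem containing an $n^{-O(\epsilon)}$ fraction of the equations. This loss is affordable: a random system with $v$ variables and $v^{1+\delta}$ equations has no dependency of size less than $v^{1-O(\delta)}$.

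\paragraph{Writing equations on an unlabeled graph (Theorem~\ref{thm:sampler-intro}).} The algorithm also has to know which variables occur in each equation, and the vertices have no names. We let the variables be vertices themselves, so that no names are needed. Vertices of very low degree are variables. A vertex of very high degree is a \emph{check} if its neighborhood is unusually correlated with exactly three variable vertices, and this triple is its \emph{label}. All of this structure is already present in $G(n,1/2)$. Since it is defined by thresholding sums, a sizable part of it can be certified after noise. We plant only the right-hand sides. Two guessed vertices split the graph into parts, so that the roles, the labels and the right-hand sides can be read from disjoint sets of edges.

\paragraph{Reaching nearly full degree (Theorem~\ref{thm:main-intro}).} With one equation per vertex we cannot pass degree $n$. A product construction gives one equation per \emph{pair} of checks and squares the size of the smallest dependency. We store its right-hand sides in the signs of codegrees. These sums overlap heavily, so their signs cannot be set one at a time. Instead we reweight the uniform measure, and prove that the low-degree Fourier coefficients of the weight are exponentially small. The key estimate applies the Schwarz lemma to a characteristic function after dividing out its Gaussian part.

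\paragraph{Large noise (Theorem~\ref{thm:hyper-intro}).} If only a fraction $\rho$ of the entries survives, a noisy sum at $t$ standard deviations comes from an original sum at about $\rho t$ standard deviations. Among $n^k$ sums we see values of $t$ of order $\sqrt{k\log n}$. For large $k$ the original sign is therefore still reliable. Indexing the variables by $\sqrt k$-subsets of vertices keeps the dependencies long.

\section{Organization}
Section~\ref{sec:graphs} treats graphs. After collecting some tools, we find the parity system inside a random graph, prove Theorem~\ref{thm:sampler-intro}, and then prove Theorem~\ref{thm:main-intro}. Section~\ref{sec:hyper} proves Theorem~\ref{thm:hyper-intro} and relies only on Section~\ref{sec:tools}.

All of our tests give the same answer on isomorphic inputs. Applying a uniformly random vertex permutation makes any distribution invariant, preserves $D$-wise uniformity, and commutes with noise. It therefore suffices to construct distributions that are not necessarily invariant, and we do so from now on.

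\section{Graphs: Upper and Lower Bounds}\label{sec:graphs}
\subsection{Probabilistic tools}\label{sec:tools}
We use the inequalities of Chernoff, Hoeffding, Bernstein and McDiarmid in their usual forms \cite{BLM13}. In particular, if the $X_w$ are independent and $\pm1$-valued, then $\Pr(\sum_wy_w(X_w-\E X_w)\ge t)\le e^{-t^2/(2\|y\|^2)}$. For uniform $z\in\{\pm1\}^m$, Stirling's formula gives
\begin{equation}\label{eq:binomial}
\Pr\Big(\sum_wz_w\ge t\Big)=e^{-(1+o(1))t^2/(2m)}\qquad\text{if }t/\sqrt m\to\infty\text{ and }t/m\to0 .
\end{equation}
Talagrand's convex distance inequality \cite{Tal95} gives $\Pr(z\in\mathcal K)\,\E e^{\dist(z,\mathcal K)^2/16}\le1$ for nonempty convex $\mathcal K\subseteq\R^m$. By Jensen's inequality,
\begin{equation}\label{eq:talagrand}
\Pr(z\in\mathcal K)\le\exp\big(-\E\dist(z,\mathcal K)^2/16\big).
\end{equation}
Finally, let $G$ be an $s\times m$ matrix of independent uniform signs and let $t\ge0$. By \cite[Theorems 4.4.5 and 4.6.1]{Ver18}, each of the following holds with probability at least $1-2e^{-t^2}$:
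\begin{equation}\label{eq:matrix}
\|G\|\le C(\sqrt s+\sqrt m+t),\qquad \|GG^T/m-I\|\le\max(\xi,\xi^2)\ \text{ where }\xi=C(\sqrt s+t)/\sqrt m .
\end{equation}

The first lemma transfers concentration to distributions with bounded independence.

\begin{lemma}\label{lem:tail}
Let $X$ be a $(\log n)^2$-wise uniform vector and let $X'$ be its $\epsilon$-noisy version. Let $Y_w$ be functions of $(X,X')$ with $|Y_w|\le2$ that depend on pairwise disjoint sets of at most four coordinate positions. Suppose that when $X$ is uniform, the $Y_w$ have mean zero and total variance at most $\sigma^2$. Then with probability at least $1-n^{-10}$,
\[ \Big|\sum_wY_w\Big|\le C\big(\sigma\sqrt{\log n}+\log n\big). \]
\end{lemma}
\begin{proof}
Let $p=2\lceil5\log n\rceil$. Each term in the expansion of $(\sum_wY_w)^p$ involves at most $4p\le(\log n)^2$ positions, so the $p$th moment is the same as for uniform $X$. In that case the $Y_w$ are independent, and integrating Bernstein's inequality bounds the $L^p$ norm of the sum by $C(\sigma\sqrt p+p)$. By Markov's inequality, the absolute value of the sum exceeds $e$ times this bound with probability at most $e^{-p}$.
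\end{proof}

The second lemma stores signs in sums with disjoint supports.

\begin{lemma}\label{lem:flip}
Let $z_1,\ldots,z_K$ be independent uniform vectors of signs, called blocks, and let $b\in\{\pm1\}^K$ be $D$-wise uniform and independent of them. Put
\[ z_i^*=b_i\sgn\Big(\sum_wz_{iw}\Big)z_i . \]
Then $b_i\sum_wz^*_{iw}\ge0$ for all $i$, and any collection of at most $D$ of the blocks $z_i^*$ is jointly uniform.
\end{lemma}
\begin{proof}
The first claim is immediate. Fix at most $D$ indices. Conditionally on the original blocks, the multipliers $b_i\sgn(\sum_wz_{iw})$ at these indices are uniform. Hence they are independent of the original blocks, and multiplying by them preserves the uniform law.
\end{proof}

\subsection{Statistics that survive noise}
\paragraph{Setting and notation.} Decreasing $\gamma$ by at most a factor of two, we assume it is rational. Set
\[ \alpha=1-\gamma/4,\qquad\delta=10^{-4}\gamma,\qquad\eta=\delta/100, \]
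\[ t_V=\sqrt{1-\alpha},\qquad t_S=\sqrt{1-\alpha-5\delta},\qquad t_E=\sqrt{\alpha+\delta}. \]
These thresholds lie in $(0,1)$, and $t_V-t_S=5\delta/(t_V+t_S)>2\eta$. Let $\tau$ be an efficiently computed integer within $2$ of $\sqrt{(n\log n)/2}$. By \eqref{eq:binomial}, for fixed $x>0$ a sum of $(1+o(1))n/4$ independent uniform signs exceeds $x\tau$ with probability $n^{-x^2+o(1)}$.

Fix an ordered pair $(a,a')$ of distinct vertices, the \emph{anchors}, and let $U=[n]\setminus\{a,a'\}$. Let $W_1,W_2,W_3$ be the sets of $w\in U$ for which $(A_{aw},A_{a'w})$ equals $(1,1)$, $(1,-1)$ and $(-1,1)$, respectively. With the convention $A_{vv}=0$, define for distinct $u,v\in U$
\[ h_v=\frac1\tau\sum_{w\in W_1}A_{vw},\qquad g_{uv}=\frac1\tau\sum_{w\in W_2}A_{uw}A_{vw}, \]
\[ f_v=\frac1\tau\sum_{w\in W_3}A_{vw},\qquad f_{uv}=\frac1\tau\sum_{w\in W_3}A_{uw}A_{vw}. \]
We write $h',g',f'$ for the same statistics computed from the noisy graph $A'$, with the sets $W_i$ also computed from $A'$. These are what the tests use.

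\paragraph{Exposing the graph in stages.} The construction uses slightly truncated statistics that depend on disjoint sets of edges.

\emph{Stage 1.} Expose the edges at the anchors, and then the edges inside $W_1$. For $v\in W_1$ put $\tilde h_v=h_v$, and let $\tilde W_1=\{v\in W_1:|\tilde h_v|<t_S\}$. Next expose the edges between $U\setminus W_1$ and $\tilde W_1$. For $v\in U\setminus W_1$ put $\tilde h_v=\tau^{-1}\sum_{w\in\tilde W_1}A_{vw}$. Define
\[ Z=\{v\in U:|\tilde h_v|\ge t_S\},\qquad S=\{v\in U:\tilde h_v\ge t_S\},\qquad V=\{v\in U:\tilde h_v\le-t_V\}, \]
and $\tilde W_i=W_i\setminus Z$, which agrees with the definition of $\tilde W_1$. The sets $S$ and $V$ are disjoint subsets of $Z$.

\emph{Stage 2.} Expose the edges between $Z$ and $\tilde W_2$. For $u,v\in Z$ define $\tilde g_{uv}$ like $g_{uv}$, summing only over $\tilde W_2$.

\emph{Stage 3.} Expose the edges between $Z$ and $\tilde W_3$. For $u,v\in Z$ define $\tilde f_v,\tilde f_{uv}$ like $f_v,f_{uv}$, summing only over $\tilde W_3$.

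Within $U$, Stage 1 exposes exactly the edges that lie inside $W_1$ or have an endpoint in $\tilde W_1$. Since $Z,\tilde W_1,\tilde W_2,\tilde W_3$ are disjoint, no edge is exposed twice.

\begin{defn}
A law on graphs is \emph{$D$-admissible} if it is generated as follows. The edges of Stages 1 and 2 are fresh uniform signs. The edges of Stage 3 are drawn from a $D$-wise uniform law, which may depend on the first two stages. All remaining edges are fresh uniform signs.
\end{defn}

The law $Q$ is admissible for every $D$ and every choice of anchors. Under a $D$-admissible law, a monomial of degree at most $D$ has the same conditional expectation given Stages 1 and 2 as it has under $Q$. Consequently, \emph{a $D$-admissible law is $D$-wise uniform}. For the same reason, conditionally on Stage 1 the edges not yet exposed are $D$-wise uniform.

\begin{lemma}\label{lem:typical}
With probability $1-n^{-\omega(1)}$, Stage 1 is \emph{typical} in the following sense. We have $|\tilde W_i|=(1+o(1))n/4$ for $i=1,2,3$. For each $x\in\{t_S,t_S+2\eta,t_V-2\eta,t_V,t_V+2\eta\}$, both $\{v:\tilde h_v\ge x\}$ and $\{v:\tilde h_v\le-x\}$ have size $n^{1-x^2+o(1)}$. In particular, $|V|=n^{\alpha+o(1)}$, and $|S|$ and $|Z|$ are $n^{\alpha+5\delta+o(1)}$.
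\end{lemma}
\begin{proof}
By Chernoff's inequality we may assume $|W_i|=(1+o(1))n/4$. Let $I\subseteq W_1$ have size $s=o(n)$. The sum $\sum_{v\in I}\tau h_v$ is a linear form in the edges inside $W_1$, and its coefficient vector has squared norm $s(|W_1|-s)+4\binom s2\le s(|W_1|+s)$. By Hoeffding's inequality, $h_v\ge x$ holds on all of $I$ with probability at most $n^{-(x^2-o(1))s}$. There are at most $(en/s)^s$ sets $I$. So for a suitable $s=n^{1-x^2+o(1)}$, fewer than $s$ vertices of $W_1$ have $h_v\ge x$, except with probability $2^{-s}$. The same holds for $h_v\le-x$.

In particular $|\tilde W_1|=(1+o(1))n/4$. Given $W_1$ and $\tilde W_1$, the values $\tilde h_v$ for $v\in U\setminus W_1$ are independent. Each lies in a given one of the two tails with probability $n^{-x^2+o(1)}$. Chernoff's inequality gives the claimed sizes, and the sizes of $\tilde W_2,\tilde W_3$ follow because $|Z|=o(n)$.
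\end{proof}

\begin{lemma}\label{lem:stable}
There is an absolute constant $c_0>0$ such that the following holds. Suppose that $A$ has a $(\log n)^2$-admissible law and $\epsilon\le c_0\gamma^2$. With probability $1-O(n^{-8})$ the pair $(A,A')$ is \emph{stable}, meaning that $|h'_v-\tilde h_v|\le\eta$ for all $v\in U$, and
\[ |g'_{uv}-\tilde g_{uv}|,\quad|f'_v-\tilde f_v|,\quad|f'_{uv}-\tilde f_{uv}|\ \le\ \eta\qquad\text{for all distinct }u,v\in Z. \]
\end{lemma}
\begin{proof}
We first bound the effect of noise. Write $\tau(g'_{uv}-g_{uv})=\sum_{w\in U\setminus\{u,v\}}Y_w$, where $Y_w$ is the change in the contribution of $w$. It depends on the four edges from $w$ to $a,a',u,v$, and $|Y_w|\le2$. For uniform $A$ it has mean zero, and it vanishes unless one of these edges changes, which has probability at most $2\epsilon$. Lemma~\ref{lem:tail} with $\sigma^2=8\epsilon n$ gives $|g'_{uv}-g_{uv}|\le C\sqrt\epsilon+o(1)$ with probability $1-n^{-10}$. This is at most $\eta/2$ if $c_0$ is small. The same argument applies to $h_v,f_v,f_{uv}$.

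To bound the effect of truncation, condition on a typical Stage 1. Each of $\tau(h_v-\tilde h_v)$, $\tau(g_{uv}-\tilde g_{uv})$, $\tau(f_v-\tilde f_v)$ and $\tau(f_{uv}-\tilde f_{uv})$ is a sum of at most $|Z|$ monomials of degree one or two, on disjoint sets of edges. None of these edges lies inside $W_1$ or touches $\tilde W_1$, so they are unexposed. By Lemma~\ref{lem:tail} with $\sigma^2=|Z|$, each sum is $o(\tau)$ with probability $1-n^{-10}$. A union bound over the $O(n^2)$ statistics completes the proof.
\end{proof}

\subsection{A parity system inside a random graph}
\begin{defn}\label{def:check}
Given arrays $(h,g)$ and a margin $\lambda\ge0$, a vertex $c\in U$ has \emph{left label} $T\subseteq U$ if $|T|=3$ and:
\begin{enumerate}
\item $h_c\ge t_S+\lambda$;
\item $h_v\le-t_V-\lambda$ and $g_{cv}\ge t_E+\lambda$ for every $v\in T$;
\item $|g_{cv}|<t_E-\lambda$ for every $v\in U\setminus T$ with $h_v\le-t_V+\lambda$.
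\end{enumerate}
A \emph{right label} is defined in the same way with $-g$ in place of $g$. A vertex has at most one label, and we denote it by $T_c$. A vertex with a label is called
\begin{itemize}
\item a \emph{check}, if the arrays are $(\tilde h,\tilde g)$ and $\lambda=0$;
\item a \emph{certified check}, if the arrays are $(h',g')$ and $\lambda=\eta$;
\item a \emph{robust check}, if the arrays are $(\tilde h,\tilde g)$ and $\lambda=2\eta$.
\end{itemize}
Let $L,R\subseteq S$ be the sets of left and right checks. Their labels are subsets of $V$.
\end{defn}

Since $t_V-2\eta>t_S$, the definition uses $\tilde g_{cv}$ only for $c,v\in Z$. Checks and robust checks are determined by Stages 1 and 2. Certified checks can be computed from $A'$ and the anchors. Changing the arrays by at most $\eta$ reduces the margin in each of the three conditions by at most $\eta$. Hence, for a stable pair,
\begin{equation}\label{eq:sandwich}
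\text{robust check}\ \Longrightarrow\ \text{certified check}\ \Longrightarrow\ \text{check},
\end{equation}
with the same side and the same label.

\begin{lemma}\label{lem:labels}
Let $\Delta=n^{\alpha-5\delta}$, and condition on a typical Stage 1.
\begin{enumerate}
\item[(a)] With probability $1-o(1)$, the parity system $b_c(x)=\prod_{v\in T_c}x_v$, $c\in L\cup R$, has no dependency of size at most $\Delta$.
\item[(b)] With probability $1-n^{-\omega(1)}$, there are at least $n^{\alpha+\delta}$ robust checks on each side.
\end{enumerate}
\end{lemma}
\begin{proof}
For $v\in Z$ let $y_v\in\{\pm1\}^{\tilde W_2}$ be the row exposed in Stage 2. These rows are independent and uniform, and $\tau\tilde g_{cv}=\langle y_c,y_v\rangle$.

(a) With probability $1-o(1)$ we have $|\langle y_u,y_v\rangle|\le n^{2/3}$ for all distinct $u,v\in V$. Condition on rows $(y_v)_{v\in V}$ with this property. For each triple $T\subseteq V$, the vector $y_T=\sum_{v\in T}y_v$ has squared norm $(3+o(1))n/4$. If $c\in S$ has label $T$, then $|\langle y_c,y_T\rangle|\ge3t_E\tau$. By Hoeffding's inequality this has probability at most $p=n^{-3\alpha-3\delta+o(1)}$. Events of this kind are independent for different $c$.

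The labels in a dependency of size $s$ form a sequence of $3s$ elements of $V$ that can be matched in equal pairs. There are at most $(3s|V|)^{3s/2}$ such sequences. So the expected number of dependencies of size $s\le\Delta$ is at most
\[ \Big(\frac{e|S|}s\Big)^s(3s|V|)^{3s/2}p^s=\Big(\sqrt s\,n^{-\alpha/2+2\delta+o(1)}\Big)^s\le n^{-\delta s/3}. \]
The sum over $s\ge1$ is $o(1)$.

(b) Let $V^\pm=\{v:\tilde h_v\le-t_V\pm2\eta\}$ and $S^-=\{c:\tilde h_c\ge t_S+2\eta\}$. Let
\[ q_+=\Pr(\tilde g_{cv}\ge t_E+2\eta),\qquad q_-=\Pr(|\tilde g_{cv}|\ge t_E-2\eta). \]
These probabilities do not change if we condition on one of the rows $y_c,y_v$. Moving a threshold by $2\eta$ changes its square by at most $5\eta$. Therefore
\[ |V^-|\ge n^{\alpha-6\eta},\qquad|V^+|\le n^{\alpha+6\eta},\qquad|S^-|\ge n^{\alpha+5\delta-6\eta}, \]
\[ q_+\ge n^{-\alpha-\delta-6\eta},\qquad q_-\le n^{-\alpha-\delta+6\eta}, \]
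and in particular $|V^+|q_-=o(1)$.

Let $\pi$ be the conditional probability, given $(y_v)_{v\in V^+}$, that a fixed $c\in S^-$ is a robust left check. It does not depend on $c$. Given $y_c$, the values $\tilde g_{cv}$ are independent, so
\[ \E\pi=\binom{|V^-|}3q_+^3(1-q_-)^{|V^+|-3}\ge n^{-3\delta-37\eta}. \]
Replacing one row $y_v$ affects the status of $c$ only if $|\tilde g_{cv}|\ge t_E-2\eta$ for the old or the new row. It therefore changes $\pi$ by at most $2q_-$. McDiarmid's inequality gives
\[ \Pr(\pi<\E\pi/2)\le\exp\Big(-\frac{(\E\pi)^2}{8|V^+|q_-^2}\Big)\le e^{-\sqrt n}. \]
Given rows with $\pi\ge\E\pi/2$, the number of robust left checks is binomial with mean $|S^-|\pi\ge\frac12n^{\alpha+2\delta-43\eta}\ge n^{\alpha+3\delta/2}$. Chernoff's inequality finishes the left side, and the right side is symmetric.
\end{proof}

We call the first two stages \emph{good} if Stage 1 is typical and both conclusions of Lemma~\ref{lem:labels} hold. This has probability $1-o(1)$. For $v\in Z$ we write $z_v\in\{\pm1\}^m$ for the row exposed in Stage 3, where $m=|\tilde W_3|$.

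\subsection{One equation per vertex: an example with a sampler}
\paragraph{The distribution.} Take anchors $(1,2)$ and draw a uniform graph. If the first two stages are good, draw a uniform $x\in\{\pm1\}^V$ and apply Lemma~\ref{lem:flip} to the rows $z_c$, $c\in L\cup R$, with the signs $b_c(x)$. Otherwise change nothing. Let $P^{(1)}$ be the resulting law.

\paragraph{Test 1.} For each ordered pair of anchors, form the equations
\[ \prod_{v\in T_c}x_v=\sgn(f'_c)\qquad\text{for all certified checks $c$ with }|f'_c|>\eta. \]
Accept if the system is solvable for some pair of anchors.

\begin{theorem}\label{thm:sampler}
The law $P^{(1)}$ is $n^{1-\gamma}$-wise uniform, and can be sampled in polynomial time to within total variation distance $o(1)$. Test 1 runs in time $O(n^8)$ and distinguishes $P^{(1)}_\epsilon$ from $Q$ for every $\epsilon\le c_0\gamma^2$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:flip} and~\ref{lem:labels}, the law is $\Delta$-admissible, and $\Delta\ge n^{1-\gamma}$. The sampler modifies the rows without checking whether the stages are good, which changes the law by $o(1)$. The running time of the test is clear.

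Under $P^{(1)}$, with probability $1-o(1)$ the stages are good and the pair $(A,A')$ is stable for the anchors $(1,2)$. By \eqref{eq:sandwich}, each certified check is then a check with the same label. It satisfies $b_c(x)\tilde f_c\ge0$, so $b_c(x)f'_c\ge-\eta$. Thus $x$ solves every equation.

Under $Q$, fix the anchors and apply Lemma~\ref{lem:stable} with $\epsilon=0$. Suppose that the pair is stable and the system is solvable. By \eqref{eq:sandwich}, some $x\in\{\pm1\}^V$ satisfies $b_c(x)\tilde f_c\ge-2\eta$ for all robust checks $c$. To bound the probability of this last event, condition on a typical Stage 1 and on a Stage 2 satisfying Lemma~\ref{lem:labels}(b). For fixed $x$ the inequalities fail independently, each with probability $n^{-4\eta^2+o(1)}\ge n^{-\delta/2}$. So the event has probability at most $2^{|V|}\exp(-n^{\alpha+\delta/2})=n^{-\omega(1)}$. Each pair of anchors therefore leads to acceptance with probability $O(n^{-8})$, and there are fewer than $n^2$ pairs.
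\end{proof}

\subsection{Storing signs in overlapping sums}
We now prove a substitute for Lemma~\ref{lem:flip} that applies to linear forms with overlapping supports. The forms must be nearly orthonormal, and their bounded combinations must be well spread.

\begin{defn}
A matrix $\Phi\in\R^{K\times M}$ is \emph{$\kappa$-flat} if for every $\theta\in[-1,1]^K$ the vector $y=\Phi^T\theta$ satisfies
\[ \big|\|y\|^2-\|\theta\|^2\big|\le\kappa\|\theta\|^2\qquad\text{and}\qquad\sum_w\min(y_w^2,y_w^4)\le\kappa\|\theta\|^2. \]
\end{defn}

A block diagonal matrix with $\kappa$-flat blocks is $\kappa$-flat. A $\kappa$-flat matrix with $\kappa\le1$ has $\|\Phi\|^2\le2$.

\begin{lemma}\label{lem:flat}
Fix $\beta\in(0,1/3)$. Let $G$ be an $s\times m$ matrix of independent uniform signs, where $s\le n^{1-3\beta}$ and $n/5\le m\le n$. Then $G/\sqrt m$ is $n^{-\beta}$-flat with probability $1-n^{-\omega(1)}$.
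\end{lemma}
\begin{proof}
The second bound in \eqref{eq:matrix}, with $t^2=n^{1-3\beta}$, gives $\|GG^T/m-I\|=O(n^{-3\beta/2})$. This implies the first condition.

Let $k=\lceil n^{1-3\beta/2}\rceil$. Apply the first bound in \eqref{eq:matrix}, with $t^2=2k\log n$, to each of the at most $n^k$ submatrices with $k$ columns. With probability $1-n^{-\omega(1)}$, all of them have squared norm $O(k\log n)$. Now let $\theta\in[-1,1]^s$ and $y=G^T\theta/\sqrt m$. The $k$ coordinates of $y$ that are largest in absolute value have $\sum y_w^2=O(k\log n/n)\|\theta\|^2$. Every other coordinate has $y_w^2\le\|y\|^2/k\le2s/k$, so these coordinates have $\sum y_w^4\le(4s/k)\|\theta\|^2$. Both contributions are $O(n^{-3\beta/2}\log n)\|\theta\|^2$.
\end{proof}

\begin{proposition}\label{prop:plant}
Fix $\beta>0$. Let $K,M\le n^2$, and let $\Phi\in\R^{K\times M}$ be $n^{-\beta}$-flat. Let $\nu$ be a $d$-wise uniform law on $\{\pm1\}^K$, where $d\ge\max(Kn^{-\beta/8},\sqrt n)$. Put $D=d/(10\log n)$. Then there is a $D$-wise uniform law $\mu$ on $\{\pm1\}^M$ such that, with probability at least $1-1/n$ over $z\sim\mu$, some $b$ in the support of $\nu$ satisfies
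\begin{equation}\label{eq:agree}
b_j(\Phi z)_j\ge-1\qquad\text{for all }j\in[K].
\end{equation}
\end{proposition}
\begin{proof}
Write $u=\Phi z$. In this proof $\E_z$ is the expectation over uniform $z$, and $n$ is large in terms of $\beta$ only.

\emph{Step 1: a smooth sign function.} Let $\Lambda=(\log n)^2$, and let $B$ be the least odd integer exceeding $(\log n)^6$. Let $\psi(x)$ be the expected majority of $B$ independent signs of mean $\sin(x/\Lambda)$. Then $|\psi|\le1$, and $\psi$ is an odd polynomial of degree at most $B$ in $\sin(x/\Lambda)$. Hence
\begin{equation}\label{eq:sine}
\psi(x)=\sum_{k=1}^B\psi_k\sin(kx/\Lambda),\qquad|\psi_k|\le2 .
\end{equation}
For $1\le x\le\Lambda$ we have $\sin(x/\Lambda)\ge1/(2\Lambda)$, so Hoeffding's inequality gives
\begin{equation}\label{eq:saturate}
1-\psi(x)=1+\psi(-x)\le2e^{-B/(8\Lambda^2)}\le n^{-10}.
\end{equation}

\emph{Step 2: the main estimate.} We claim that for all $F\subseteq[K]$ and $J\subseteq[M]$ with $|J|\le|F|$,
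\begin{equation}\label{eq:key}
\Big|\E_z\Big[z^J\prod_{j\in F}\psi(u_j)\Big]\Big|\le n^{-\beta|F|/5}.
\end{equation}
Fix $\theta\in[-1,1]^K$ supported on $F$, and consider the entire function
\[ \Gamma(\zeta)=e^{\zeta^2\|\theta\|^2/2}\,\E_z\Big[z^J\prod_{j\in F}\sin(\zeta\theta_ju_j)\Big],\qquad\zeta\in\mathbb C. \]
It vanishes to order at least $|F|$ at $0$. We bound it on the circle $|\zeta|=n^{\beta/4}$.

Writing each sine in terms of exponentials expresses the product as a sum of $2^{|F|}$ terms $e^{i\zeta\langle y,z\rangle}$, with coefficients of modulus $2^{-|F|}$. Here $y=\Phi^T\theta'$, and $\theta'$ is obtained from $\theta$ by changing signs. For each such $y$, independence of the coordinates of $z$ gives
\begin{align*}
\Big|e^{\zeta^2\|\theta\|^2/2}\,\E_z\big[z^Je^{i\zeta\langle y,z\rangle}\big]\Big|
=\big|e^{\zeta^2(\|\theta\|^2-\|y\|^2)/2}\big|&\prod_{w\in J}\big|e^{(\zeta y_w)^2/2}\sin(\zeta y_w)\big|\\
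\times&\prod_{w\notin J}\big|e^{(\zeta y_w)^2/2}\cos(\zeta y_w)\big| .
\end{align*}
Since $\|\theta\|^2\le|F|$, flatness bounds the first factor by $e^{|F|}$. For every $s\in\mathbb C$,
\[ |e^{s^2/2}\cos s|\le e^{C\min(|s|^2,|s|^4)},\qquad|e^{s^2/2}\sin s|\le Ce^{C\min(|s|^2,|s|^4)}. \]
Indeed, for $|s|\le1$ we have $e^{s^2/2}\cos s=1+O(|s|^4)$ and $e^{s^2/2}\sin s=O(1)$. For $|s|\ge1$ both left-hand sides are at most $e^{3|s|^2/2}$. By flatness again,
\[ \sum_w\min(|\zeta y_w|^2,|\zeta y_w|^4)\le|\zeta|^4\sum_w\min(y_w^2,y_w^4)\le|F|. \]
As $|J|\le|F|$, we conclude that $|\Gamma|\le C^{|F|}$ on the circle. The maximum principle applied to $\Gamma(\zeta)/\zeta^{|F|}$ now yields
\[ \Big|\E_z\Big[z^J\prod_{j\in F}\sin(B\theta_ju_j)\Big]\Big|\le|\Gamma(B)|\le(CBn^{-\beta/4})^{|F|}. \]
By \eqref{eq:sine}, $\prod_{j\in F}\psi(u_j)$ is a linear combination of such products of sines, with coefficients whose absolute values sum to at most $(2B)^{|F|}$. Since $B$ is polylogarithmic, \eqref{eq:key} follows.

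There are at most $(eK/s)^s\le(en^{\beta/8})^s$ sets $F$ of size $s>d$. So for every $J$ with $|J|\le d$,
\begin{equation}\label{eq:sum}
\sum_{|F|>d}\Big|\E_z\Big[z^J\prod_{j\in F}\psi(u_j)\Big]\Big|\le\sum_{s>d}\big(en^{\beta/8-\beta/5}\big)^s\le e^{-d}.
\end{equation}

\emph{Step 3: the measure.} Define the nonnegative function
\[ H(z)=\E_{b\sim\nu}\prod_{j=1}^K\big(1+b_j\psi(u_j)\big)=1+\sum_{|F|>d}\E_\nu[b^F]\prod_{j\in F}\psi(u_j), \]
where the second equality uses the $d$-wise uniformity of $\nu$. Write $\hat H(J)=\E_z[z^JH]$. By \eqref{eq:sum}, $|\E_zH-1|\le e^{-d}$, and $|\hat H(J)|\le e^{-d}$ for $1\le|J|\le D$. There are at most $M^D\le e^{d/5}$ such sets $J$. Hence $H_0=\sum_{1\le|J|\le D}\hat H(J)z^J$ satisfies $|H_0|\le e^{-d/2}$ everywhere.

Let $\mu$ have density proportional to $H-H_0+e^{-d/2}$ with respect to the uniform measure. This function is nonnegative, has mean at least $1$, and has no Fourier coefficients in degrees between $1$ and $D$. So $\mu$ is exactly $D$-wise uniform, and its density is at most $H+2e^{-d/2}$.

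\emph{Step 4: the signs agree.} The rows of $\Phi$ have squared norm at most $2$, and $D\ge(\log n)^2$. Lemma~\ref{lem:tail} therefore gives $\mu(\max_j|u_j|>\Lambda)\le n^{-8}$.

Let $\mathcal B$ be the set of $z$ with $\max_j|u_j|\le\Lambda$ for which no $b$ in the support of $\nu$ satisfies \eqref{eq:agree}. If $z\in\mathcal B$, then every such $b$ has an index $j$ with $-\Lambda\le b_ju_j<-1$. For this index $1+b_j\psi(u_j)\le n^{-10}$ by \eqref{eq:saturate}. Thus on $\mathcal B$,
\[ H\le n^{-10}\sum_{j=1}^KH_j,\qquad\text{where }H_j=\E_{b\sim\nu}\prod_{i\ne j}\big(1+b_i\psi(u_i)\big). \]
Each $H_j$ is nonnegative on the whole cube. Expanding it as in Step 3 and using \eqref{eq:sum} gives $\E_zH_j\le2$. So $\mu(\mathcal B)\le2n^{-8}+2e^{-d/2}$, and the proposition follows.
\end{proof}

\subsection{One equation per pair: failure of polynomials of nearly full degree}
Introduce variables $x_{vc}$ for $v\in V$ and $c\in L\cup R$. Consider the parity system
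\begin{equation}\label{eq:product}
b_{cc'}(x)=\prod_{v\in T_c}x_{vc'}\prod_{v\in T_{c'}}x_{vc},\qquad(c,c')\in L\times R .
\end{equation}

\begin{lemma}\label{lem:product}
If the first two stages are good, then \eqref{eq:product} has no dependency of size at most $\Delta^2$.
\end{lemma}
\begin{proof}
Let $F\subseteq L\times R$ be a dependency. For fixed $c'\in R$, the variable $x_{vc'}$ occurs exactly in the monomials $b_{cc'}$ with $v\in T_c$. So the column $\{c:(c,c')\in F\}$ is either empty or a dependency of the system in Lemma~\ref{lem:labels}(a). The same holds for rows. Some column is nonempty, so more than $\Delta$ rows are nonempty, and each of them has more than $\Delta$ elements.
\end{proof}

\paragraph{The distribution.} Let $\beta=\gamma/15$. Take anchors $(1,2)$ and generate Stages 1 and 2 uniformly. In Stage 3, first draw the rows $z_v$, $v\in Z\setminus L$, uniformly. Let $G$ be the matrix with rows $z_{c'}$, $c'\in R$. If the first two stages are not good, or if $G/\sqrt m$ is not $n^{-\beta}$-flat, draw the rows indexed by $L$ uniformly as well.

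Otherwise let $\Phi$ be block diagonal with $|L|$ copies of $G/\sqrt m$. For $z=(z_c)_{c\in L}$ we have
\[ (\Phi z)_{cc'}=\langle z_c,z_{c'}\rangle/\sqrt m=(\tau/\sqrt m)\,\tilde f_{cc'}. \]
Let $\nu$ be the law of \eqref{eq:product} for uniform $x$, and let $d=\Delta^2=n^{2\alpha-10\delta}$. By Lemma~\ref{lem:product}, $\nu$ is $d$-wise uniform. We have $K=|L||R|\le n^{2\alpha+12\delta}$ and $22\delta\le\beta/8$, so Proposition~\ref{prop:plant} applies. Draw $z$ from the law $\mu$ that it provides.

In both cases all remaining edges are uniform. Let $P^{(2)}$ be the resulting law.

\paragraph{Test 2.} For each ordered pair of anchors, form the equations
\[ \prod_{v\in T_c}x_{vc'}\prod_{v\in T_{c'}}x_{vc}=\sgn(f'_{cc'}) \]
for all certified left checks $c$ and certified right checks $c'$ with $|f'_{cc'}|>2\eta$. Accept if the system is solvable for some pair of anchors.

\begin{theorem}\label{thm:main}
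The law $P^{(2)}$ is $n^{2-\gamma}$-wise uniform. Test 2 runs in time $O(n^8)$ and distinguishes $P^{(2)}_\epsilon$ from $Q$ for every $\epsilon\le c_0\gamma^2$.
\end{theorem}
\begin{proof}
Let $D=\Delta^2/(10\log n)\ge n^{2-\gamma}$. Given Stages 1 and 2, the Stage 3 rows outside $L$ are uniform, and given these, the rows in $L$ are $D$-wise uniform. So $P^{(2)}$ is $D$-admissible, and hence $D$-wise uniform. The test solves fewer than $n^2$ linear systems, each with at most $n^2$ equations and variables. This takes time $O(n^8)$, which dominates the cost of computing the statistics and labels.

\emph{The planted case.} Consider the anchors $(1,2)$. With probability $1-o(1)$ the first two stages are good. Then $|R|\le n^{\alpha+6\delta}\le n^{1-3\beta}$, so $G/\sqrt m$ is $n^{-\beta}$-flat with probability $1-o(1)$ by Lemma~\ref{lem:flat}. By Proposition~\ref{prop:plant}, with probability $1-o(1)$ there is an $x$ such that
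\[ b_{cc'}(x)\tilde f_{cc'}\ge-\sqrt m/\tau\ge-\eta\qquad\text{for all }(c,c')\in L\times R . \]
By Lemma~\ref{lem:stable}, the pair $(A,A')$ is also stable with probability $1-o(1)$. Then certified checks are checks with the same sides and labels, and $b_{cc'}(x)f'_{cc'}\ge-2\eta$. So $x$ solves every equation of the test.

\emph{The null case.} Let $A\sim Q$, take $\epsilon=0$, and fix the anchors. Except with probability $n^{-\omega(1)}$, Stage 1 is typical and Lemma~\ref{lem:labels}(b) holds. Using only Stages 1 and 2, choose sets $L_0,R_0$ of robust left and right checks, each of size $\ell=\lceil n^{\alpha+\delta}\rceil$. If the pair is stable and the system is solvable, then by \eqref{eq:sandwich} there is an $x\in\{\pm1\}^{V\times(L_0\cup R_0)}$ with
\begin{equation}\label{eq:null}
b_{cc'}(x)\langle z_c,z_{c'}\rangle\ge-3\eta\tau\qquad\text{for all }(c,c')\in L_0\times R_0 .
\end{equation}
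We bound the probability that such an $x$ exists.

Condition on Stages 1 and 2 and on the matrix $G_0$ with rows $z_{c'}$, $c'\in R_0$. By Lemma~\ref{lem:flat} we may assume $\|G_0\|^2\le2m$. Fix $x$ and $c\in L_0$, and consider the convex set
\[ \mathcal K_c=\{y\in\R^m:\ b_{cc'}(x)\langle y,z_{c'}\rangle\ge-3\eta\tau\ \text{ for all }c'\in R_0\}. \]
Let $X_c$ count the $c'\in R_0$ with $b_{cc'}(x)\langle z_c,z_{c'}\rangle\le-4\eta\tau$. Every $y\in\mathcal K_c$ satisfies
\[ 2m\|z_c-y\|^2\ge\|G_0(z_c-y)\|^2\ge\eta^2\tau^2X_c . \]
Since $\tau^2/m\to\infty$, we get $\dist(z_c,\mathcal K_c)^2\ge X_c$. By \eqref{eq:binomial}, $\E X_c=\ell n^{-16\eta^2+o(1)}\ge16n^{\alpha+\delta/2}$. Hence \eqref{eq:talagrand} gives
\[ \Pr(z_c\in\mathcal K_c)\le\exp(-n^{\alpha+\delta/2}). \]
The rows $z_c$, $c\in L_0$, are independent, and $|V|=n^{\alpha+o(1)}$. So the probability that \eqref{eq:null} holds for some $x$ is at most
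\[ 2^{2\ell|V|}\exp(-\ell n^{\alpha+\delta/2})=n^{-\omega(1)}. \]
Adding the probability that the pair is not stable, each pair of anchors leads to acceptance with probability $O(n^{-8})$. A union bound over the anchors completes the proof.
\end{proof}

\section{Hypergraphs with Large Noise}\label{sec:hyper}
\paragraph{Model.} Given $\rho\in(0,1)$, set
\[ j=\lceil64/\rho^2\rceil,\qquad k=j^2,\qquad r=k+2,\qquad t=2\sqrt j,\qquad t'=\sqrt{(k-j-2)/2}. \]
Then $t'\ge j/2$, so $\rho t'\ge4\sqrt j$ and
\begin{equation}\label{eq:gap}
\rho t'-t\ge2\sqrt j .
\end{equation}
In this section $\tau$ is an efficiently computed integer within $2$ of $\sqrt{2n\log n}$, and $D=n^{1/j}/j$.

Let $A$ be an $r$-uniform hypergraph, fix anchors $(a,a')$, and let $U=[n]\setminus\{a,a'\}$. For each $k$-set $T\subseteq U$ define
\[ g_T=\frac1\tau\sum_{w\in U\setminus T}A_{T\cup\{w,a\}},\qquad f_T=\frac1\tau\sum_{w\in U\setminus T}A_{T\cup\{w,a'\}}, \]
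and let $g'_T,f'_T$ be the same statistics of $A'$. Call $T$ \emph{active} if $g_T\ge t$. Call two $k$-sets \emph{neighbors} if they share exactly $k-1$ elements. The variables are signs $x_I$ indexed by the $j$-subsets of $U$, and the parity system is
\[ b_T(x)=\prod_{I\subseteq T,\ |I|=j}x_I . \]

\subsection{Failure of low-degree polynomials}
\begin{lemma}\label{lem:active}
Under $Q$, with probability $1-o(1)$ the active family is \emph{good} in the following sense: it contains no dependency of size at most $D$, and every $k$-set has fewer than $k$ active neighbors.
\end{lemma}
\begin{proof}
The sums defining $g_T$ and $g_{T'}$ share at most one hyperedge when $T\ne T'$. So for a family $F$ of $s\le\sqrt n$ sets, the linear form $\sum_{T\in F}\tau g_T$ has a coefficient vector of squared norm at most $sn+s^2$. By Hoeffding's inequality,
\begin{equation}\label{eq:active}
\Pr(\text{all members of $F$ are active})\le n^{-(1-o(1))t^2s}\le n^{-3js}.
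\end{equation}
There are at most $n^k(kn)^k$ ways to choose a set together with $k$ of its neighbors. So \eqref{eq:active} gives the second property.

Let $F$ be a dependency of size $s\le D$, and let $v\in T\in F$. We claim that $v$ lies in more than $j$ members of $F$. Suppose not. For each of the at most $j-1$ other members $T'\ni v$, choose a vertex of $T\setminus T'$. Extend these vertices and $v$ to a $j$-subset $I$ of $T$. Then $T$ is the only member of $F$ containing $I$, which is impossible in a dependency.

Hence $F$ spans at most $ks/j=js$ vertices. Since $js\le n^{1/j}$, the number of such families is at most $n^{js}(js)^{ks}\le n^{2js}$. By \eqref{eq:active}, the expected number of active dependencies of size at most $D$ is at most $\sum_{s\ge1}n^{-js}=o(1)$.
\end{proof}

\paragraph{The distribution.} Take anchors $(a,a')=(1,2)$ and draw a uniform hypergraph. The active family is determined by the hyperedges that contain $a$. For an active $T$, its \emph{block} consists of the hyperedges $T\cup\{w,a'\}$, $w\in U\setminus T$, such that $T$ is the only active subset of $T\cup\{w\}$. The blocks are disjoint, and none of their hyperedges contains $a$. If the active family is good, draw a uniform $x$ and apply Lemma~\ref{lem:flip} to the blocks with the signs $b_T(x)$. Otherwise change nothing. Let $P^{(3)}$ be the resulting law.

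\begin{lemma}\label{lem:hyper-law}
The law $P^{(3)}$ is $D$-wise uniform. For each $k$-set $T\subseteq U$, the hyperedges occurring in $g_T$ and $f_T$ are jointly uniform under $P^{(3)}$. If the active family is good, then $b_T(x)f_T\ge-1$ for every active $T$.
\end{lemma}
\begin{proof}
Condition on the hyperedges containing $a$, which are uniform. If the active family is not good, all other hyperedges are uniform too. If it is good, then by Lemma~\ref{lem:flip} every set of other hyperedges that meets at most $D$ blocks is uniform. This proves the first claim. It also proves the second, because the hyperedges of $f_T$ meet only the blocks of $T$ and of its active neighbors, and there are at most $k\le D$ of these. Finally, if $T$ is active, then fewer than $k$ terms of $f_T$ lie outside its block. So $b_T(x)f_T\ge-k/\tau\ge-1$.
\end{proof}

\subsection{Detection algorithm}
\paragraph{Test 3.} For each ordered pair of anchors, call $T$ \emph{selected} if $g'_T\ge t'$ and $|f'_T|\ge t'$. Form the equations $b_T(x)=\sgn(f'_T)$ for all selected $T$. Accept if the system is solvable for some pair of anchors.

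\begin{theorem}\label{thm:hyper}
The law $P^{(3)}$ is $n^{1/(2j)}$-wise uniform, and can be sampled in polynomial time to within total variation distance $o(1)$. Test 3 runs in polynomial time and distinguishes $P^{(3)}_\epsilon$ from $Q$ for every $\epsilon\le1-\rho$.
\end{theorem}
\begin{proof}
Uniformity follows from Lemma~\ref{lem:hyper-law}. The sampler skips the check that the active family is good. The test solves fewer than $n^2$ linear systems, each with at most $n^k$ equations and variables.

\emph{The planted case.} Consider the anchors $(1,2)$ and fix $T$. By Lemma~\ref{lem:hyper-law}, the original and noisy hyperedges occurring in $g_T$ and $f_T$ have the same joint law as under $Q$. By \eqref{eq:binomial}, $T$ is selected with probability
\[ n^{-2t'^2+o(1)}=n^{-k+j+2+o(1)}. \]
Given the noisy values of these hyperedges, their original values are independent, with means $(1-\epsilon)A'_e$. If $T$ is selected, both $g_T$ and $\sgn(f'_T)f_T$ therefore have conditional mean at least $\rho t'$. By Hoeffding's inequality and \eqref{eq:gap}, each of them is less than $t$ with conditional probability at most $n^{-4j+o(1)}$. Summing over $T$, the expected number of selected sets for which this happens is at most $n^{-3j+2+o(1)}=o(1)$.

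So with probability $1-o(1)$ the active family is good, and every selected $T$ is active and has $\sgn(f'_T)f_T\ge t>1$. Since $b_T(x)f_T\ge-1$, this forces $b_T(x)=\sgn(f'_T)$. Hence the test accepts.

\emph{The null case.} Fix the anchors. Group the $k$-subsets of $U$ by the sum of their elements modulo $n$, and let $\mathcal F$ be the largest group. Then $|\mathcal F|=\Omega(n^{k-1})$, and no two members of $\mathcal F$ are neighbors. So the statistics $g'_T,f'_T$, $T\in\mathcal F$, involve disjoint sets of hyperedges and are independent under $Q$. By Chernoff's inequality, with probability $1-n^{-\omega(1)}$ at least $n^{j+1/2}$ members of $\mathcal F$ are selected. Given which members are selected, their right-hand sides are independent uniform signs. There are at most $n^j$ variables, so these equations are solvable with probability at most $2^{n^j-n^{j+1/2}}$. A union bound over the anchors completes the proof.
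\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AGM03} N. Alon, O. Goldreich, and Y. Mansour. Almost $k$-wise independence versus $k$-wise independence. \emph{Information Processing Letters}, 88, 2003.
\bibitem{BES80} L. Babai, P. Erd\H{o}s, and S. M. Selkow. Random graph isomorphism. \emph{SIAM Journal on Computing}, 9, 1980.
\bibitem{BLRS26} J. B{\l}asiok, P. Lou, A. Rosen, and M. Sudan. Expanders meet Reed--Muller: easy instances of noisy $k$-XOR. arXiv:2604.04188, 2026.
\bibitem{BLM13} S. Boucheron, G. Lugosi, and P. Massart. \emph{Concentration Inequalities}. Oxford University Press, 2013.
\bibitem{BHJK25} R.-D. Buhai, J.-T. Hsieh, A. Jain, and P. K. Kothari. The quasi-polynomial low-degree conjecture is false. In \emph{FOCS}, 2025. arXiv:2505.17360.
\bibitem{CL26} X. Chen and S. Li. Low-degree hardness rules out eigenvalue tests but not eigenvector tests. arXiv:2611.34728, 2026.
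\bibitem{DK22} I. Diakonikolas and D. M. Kane. Non-Gaussian component analysis via lattice basis reduction. In \emph{COLT}, 2022.
\bibitem{FKO06} U. Feige, J. H. Kim, and E. Ofek. Witnesses for non-satisfiability of dense random 3CNF formulas. In \emph{FOCS}, 2006.
\bibitem{For66} G. D. Forney. Generalized minimum distance decoding. \emph{IEEE Transactions on Information Theory}, 12, 1966.
\bibitem{HW21} J. Holmgren and A. S. Wein. Counterexamples to the low-degree conjecture. In \emph{ITCS}, 2021. arXiv:2004.08454.
\bibitem{Hop18} S. B. Hopkins. \emph{Statistical Inference and the Sum of Squares Method}. PhD thesis, Cornell University, 2018.
\bibitem{HS17} S. B. Hopkins and D. Steurer. Efficient Bayesian estimation from few samples: community detection and related problems. In \emph{FOCS}, 2017.
\bibitem{HKK26} J.-T. Hsieh, D. M. Kane, P. K. Kothari, J. Li, S. Mohanty, and S. Tiegel. Rigorous implications of the low-degree heuristic. In \emph{STOC}, 2026. arXiv:2601.05850.
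\bibitem{HM24} H. Huang and E. Mossel. Low degree hardness for broadcasting on trees. arXiv:2402.13359, 2024.
\bibitem{HM25} H. Huang and E. Mossel. Optimal low degree hardness for broadcasting on trees. arXiv:2502.04861, 2025.
\bibitem{JM04} S. Janson and E. Mossel. Robust reconstruction on trees is determined by the second eigenvalue. \emph{Annals of Probability}, 32, 2004.
\bibitem{JV26} H. Jia and A. Vijayaraghavan. Low-degree method fails to predict robust subspace recovery. In \emph{COLT}, 2026. arXiv:2603.02594.
\bibitem{KM22} F. Koehler and E. Mossel. Reconstruction on trees and low-degree polynomials. In \emph{NeurIPS}, 2022. arXiv:2109.06915.
\bibitem{KWB19} D. Kunisky, A. S. Wein, and A. S. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.
\bibitem{Mao26} S. Mao. The polynomial-time low-degree conjecture is false. arXiv:2607.20318, 2026.
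\bibitem{SW22} T. Schramm and A. S. Wein. Computational barriers to estimation from low-degree polynomials. \emph{Annals of Statistics}, 50, 2022.
\bibitem{Tal95} M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. \emph{Publications Math\'ematiques de l'IH\'ES}, 81, 1995.
\bibitem{Ver18} R. Vershynin. \emph{High-Dimensional Probability}. Cambridge University Press, 2018.
\bibitem{Wein25} A. S. Wein. Computational complexity of statistics: new insights from low-degree polynomials. arXiv:2506.10748, 2025.
\bibitem{ZSWB22} I. Zadik, M. J. Song, A. S. Wein, and J. Bruna. Lattice-based methods surpass sum-of-squares in clustering. In \emph{COLT}, 2022.
\end{thebibliography}

\end{document}
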